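\documentclass[a4paper,12pt]{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{question}{Question}

\def\End{\operatorname{End}\nolimits}
\def\Ext{\operatorname{Ext}\nolimits}
\def\Map{\operatorname{Map}\nolimits}
\def\HH{\operatorname{HH}\nolimits}
\def\GL{\operatorname{GL}\nolimits}
\def\OO{\mathcal O}
\def\Z{\mathbb Z}
\def\F{\mathbb F}

\title[Finitely many algebras of each dimension]{Finitely many algebras of each dimension derived equivalent to a block}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

Fix a prime $p$, an algebraically closed field $k$ of characteristic
$p$, and a complete discrete valuation ring $\OO$ of characteristic
zero with residue field $k$.

Donovan's Conjecture says that the blocks of finite groups with a given
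defect group $D$ fall into finitely many Morita equivalence classes. Its
weak form says only that their Cartan invariants are bounded. For
abelian $D$, Brou\'e's Conjecture would put these blocks into finitely
many derived equivalence classes, but Rickard \cite{Ri13} showed that
one such class can contain algebras with arbitrarily large Cartan
invariants. He asked \cite[Question 1]{Ri13} whether infinitely many
Morita inequivalent algebras with \emph{bounded} Cartan invariants can
be derived equivalent to one block.

The difficulty in this question is the one that separates the two forms
of Donovan's Conjecture: algebras of a fixed dimension come in families
that depend on scalars. Kessar \cite{Ke} proved that Donovan's
Conjecture is equivalent to its weak form together with a bound on
Morita--Frobenius numbers, which control these scalars, and Eaton,
Eisele and Livesey \cite{EEL} proved the same over $\OO$. Bounds of
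this kind have been obtained from the Classification of Finite Simple
Groups, for example for quasisimple groups in \cite{FK}, and very
recently for quaternion defect groups in \cite{EEKLS}. A proof of
Donovan's Conjecture in general, which treats Cartan invariants and
scalars separately by reduction to quasisimple groups, has been
announced in \cite{OA1,OA2}.

These results do not decide Rickard's question, because the algebras it
concerns need not be blocks. Nor is there a formal reason for
finiteness. Chen, Pan and Xi \cite{CPX} found infinitely many derived
equivalent, Morita inequivalent algebras of the same dimension over any
field with a non-zero element that is not a root of unity.

In this paper we show that the answer to Rickard's question is ``no'',
for every block. In fact we prove the following (Theorem~\ref{main}).

\begin{quote}
\emph{For each $d$, there are up to isomorphism only finitely many
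$k$-algebras of dimension $d$ that are derived equivalent, or even
stably equivalent of Morita type, to a block of a finite group.}
\end{quote}

Here the group and the block are allowed to vary, and the same is true
over $\OO$. It follows that, for each $D$, the weak form of Donovan's
Conjecture implies the full conjecture over both $k$ and $\OO$. The
proof makes no use of the Classification, or of \cite{OA1,OA2}.

The idea is as follows. There are only finitely many algebras of each
dimension whose second Hochschild cohomology vanishes, since each has an
open orbit in the variety of algebras \cite{Ga}. For a group algebra,
this cohomology is the sum of the groups $H^2(BC_G(g))$ over the
conjugacy classes of $G$, and is rarely zero. But a group algebra is
also defined over the sphere spectrum, and there the corresponding
groups are the second stable cohomotopy groups of the spaces $BC_G(g)$,
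which do vanish, by the Segal Conjecture \cite{Ca}. We replace the
sphere by a simpler ring spectrum built from $K$-theory, for which the
vanishing follows from a theorem of Atiyah and is uniform enough to make
a successive approximation converge. We show that every algebra stably
equivalent of Morita type to a block lifts to this ring spectrum, and
that the lift is rigid.

Group algebras over $K$-theory and over the sphere have been studied in
connection with block theory by Treumann \cite{Tr} and by Feng, Treumann
and Yuan \cite{FTY}. Our lifting argument is in the spirit of
\cite{RiL}, and our use of rigidity over Witt vectors to prove
finiteness was suggested by Eisele's theorem on rigid lattices
\cite{Ei}.

\section{The main theorem}

\subsection{Notation and preliminaries}

For a perfect ring $F$ of characteristic $p$, let $W(F)$ be its ring of
Witt vectors and $W_m(F)=W(F)/p^m$. We write $W=W(k)$, so that $\OO$ is
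a $W$-algebra. An {\bf order} is an algebra that is free of finite rank
over its base ring.

Recall \cite{Bro} that a {\bf stable equivalence of Morita type} between
orders $A$ and $B$ over $k$ or $\OO$ is given by finitely generated
bimodules ${}_AM_B$ and ${}_BM'_A$, projective on each side, such that
$M\otimes_BM'$ is the direct sum of $A$ and a projective bimodule, and
$M'\otimes_AM$ is the direct sum of $B$ and a projective bimodule.

Our reference for ring spectra is \cite{HA}. A commutative ring spectrum
$R$ is an $\mathbb E_\infty$-ring, and an $R$-algebra is an
$\mathbb E_1$-algebra in $R$-modules. It is {\bf finite free} if it is
equivalent to some $R^d$ as a module. Ordinary rings and modules are
regarded as spectra concentrated in degree zero. A spectrum is {\bf
bounded} if it has only finitely many non-zero homotopy groups, and we
write
$$
X[a,b)=\tau_{\geq a}\tau_{<b}X .
$$

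For an $R$-algebra $\Gamma$, a $\Gamma$-bimodule $X$ and an $R$-module
$N$, put
$$
\HH^n(\Gamma,X)=\pi_{-n}\Map_{\Gamma\text{-}\Gamma}(\Gamma,X),\qquad
H^n(\Gamma;N)=\HH^n(\Gamma,\Gamma\otimes_RN),
$$
where bimodules are taken over $R$. The functor $H^*(\Gamma;-)$ takes
fibre sequences to long exact sequences. If $N$ is a module for a
commutative $R$-algebra $R'$, then
$H^n(\Gamma;N)=H^n(\Gamma\otimes_RR';N)$, the latter computed over $R'$.
Suppose $R$ is connective and $\Gamma$ is finite free. Taking
$R'=\pi_0R$, we see that if $N$ is concentrated in degree zero, then
$H^*(\Gamma;N)$ is the cohomology of $C^*(\pi_0\Gamma)\otimes N$, where
$C^*$ is the usual Hochschild complex. By induction on Postnikov towers,
$H^*(\Gamma;-)$ commutes with direct sums of modules whose homotopy lies
in a fixed finite range of degrees.

A {\bf square-zero extension} $Y'\to Y$ with fibre $X$ is given by a
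pullback of two sections $\eta,\eta_0:Y\to Y\oplus\Sigma X$ of the
trivial extension, where $\eta_0$ is the zero section. We need two facts
about these.

\begin{enumerate}
\item[(S1)] Let $\mathcal C$ be a presentably symmetric monoidal stable
$\infty$-category with a $t$-structure such that $\mathcal C_{\geq0}$
contains the unit and is closed under tensor products, and let $n\geq1$.
A map of associative, or of commutative, algebras in
$\mathcal C_{\geq0}$ whose fibre lies in
$\mathcal C_{\geq n}\cap\mathcal C_{<2n}$ is a square-zero extension,
functorially in the map \cite[Theorem 7.4.1.26, Corollary
7.4.1.27]{HA}.

\item[(S2)] If $Y'\to Y$ is a square-zero extension of $R$-algebras with
connective fibre $X$, then a map $\Gamma\to Y$ lifts to $Y'$ if and only
if a natural class in $\HH^2(\Gamma,X)$ vanishes. Indeed, a lift is a
null-homotopy of the derivation $\Gamma\to\Sigma X$ obtained from
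$\eta$, and derivations are bimodule maps from the fibre of
$\Gamma\otimes_R\Gamma\to\Gamma$ \cite[Theorem 7.3.5.1]{HA}.
\end{enumerate}

\begin{lemma}\label{obstruction}
Let $\Gamma$ be a finite free algebra over a connective commutative ring
spectrum $R_0$. Let $R'\to R$ be a square-zero extension of connective
commutative $R_0$-algebras with connective fibre $N$, let $\Gamma'$ be a
finite free $R'$-algebra, and let
$\varphi:\Gamma\otimes_{R_0}R\to\Gamma'\otimes_{R'}R$ be an equivalence
of $R$-algebras. There is a class in $H^2(\Gamma;N)$, natural for maps
of square-zero extensions, that vanishes if and only if $\varphi$ lifts
to an equivalence $\Gamma\otimes_{R_0}R'\to\Gamma'$.
\end{lemma}

\begin{proof}
Tensoring the pullback square that defines $R'$ with $\Gamma'$ over $R'$
exhibits $\Gamma'$ as a square-zero extension of $\Gamma'\otimes_{R'}R$
with fibre $(\Gamma'\otimes_{R'}R)\otimes_RN$. Via $\varphi$, this is
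the $\Gamma$-bimodule $\Gamma\otimes_{R_0}N$. Now apply (S2). Any lift
of $\varphi$ is an equivalence, since the kernel of $\pi_0R'\to\pi_0R$
has square zero.
\end{proof}

From now on, fix a power $q>1$ of $p$. Call an order $\Lambda$ over a
commutative ring {\bf $q$-acyclic} if its Hochschild complex
$(C^*(\Lambda),\delta)$ has a linear operator $h$ of degree $-1$ with
$$
\delta h+h\delta=q\quad\text{on $C^n(\Lambda)$ for all $n\geq2$.}
$$
This property is preserved by extension of scalars and by ultraproducts.
Over $W$ it is equivalent to $q\HH^n(\Lambda,\Lambda)=0$ for all
$n\geq2$, since $C^*(\Lambda)$ is then a direct sum of complexes of the
form $W$ and $W\xrightarrow{p^a}W$. Part (a) of the next lemma is
essentially due to Higman \cite{Hi}.

\begin{lemma}\label{acyclic}
\textup{(a)} Let $\Lambda$ and $\Lambda'$ be orders over a $p$-adically
complete commutative ring without $p$-torsion. If $\Lambda$ is
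$q$-acyclic and $\Lambda/pq^2\cong\Lambda'/pq^2$, then
$\Lambda\cong\Lambda'$.

\textup{(b)} Let $\Gamma$ be a finite free algebra over a connective
commutative ring spectrum, with $\pi_0\Gamma$ $q$-acyclic. If $N\to N'$
is a map of bounded connective modules that is an equivalence modulo
$p$, then $H^2(\Gamma;N)\to H^2(\Gamma;N')$ is surjective.
\end{lemma}

\begin{proof}
(a) Identify the underlying modules so that the multiplications satisfy
$\mu'=\mu+p^nf$, where $pq^2$ divides $p^n$. Associativity gives
$\delta f\equiv0$ modulo $p^n$, so $g=(p^n/q)hf$ satisfies
$\delta g\equiv p^nf$ modulo $p^{2n}/q$. Transporting $\mu'$ along $1+g$
gives a multiplication congruent to $\mu+p^nf-\delta g$, and so to
$\mu$, modulo $p^{2n}/q^2$. This is a multiple of $p^{n+1}$, so we can
repeat the process and pass to the limit.

(b) The cofibre $N''$ is bounded and connective, and $p$ acts invertibly
on its homotopy groups. For $i\geq0$, the group
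$H^{2+i}(\Gamma;\pi_iN'')$ is killed by $q$, and so is zero. Hence
$H^2(\Gamma;N'')=0$.
\end{proof}

\subsection{A vanishing theorem}

Let $KU$ be $p$-complete complex $K$-theory, with
$\pi_*KU=\Z_p[\beta^{\pm1}]$, and let $ku$ be its connective cover. Put
$\lambda=1+q$. The Adams operation $\psi=\psi^\lambda$ is an
automorphism of $KU$ as a commutative ring spectrum \cite{GH}, with
$\psi\beta=\lambda\beta$. Let $T$ be the equalizer of $\psi$ and the
identity, so that as a spectrum $T$ is the fibre of $\theta=\psi-1$, and
let
$$
j=\tau_{\geq0}T .
$$
This is a commutative ring spectrum with $\pi_0j=\Z_p$. For $i\geq1$ we
have $\pi_{2i}j=0$, and $\pi_{2i-1}j=\Z_p/(\lambda^i-1)$ is finite.

The following is a standard consequence of finite generation in group
cohomology (compare \cite{BG}).

\begin{lemma}\label{torsion}
For a finite group $Q$, there is an $s$ such that $\beta^s$ annihilates
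all $\beta$-power torsion in $ku^*(BQ)$ and in $ku^*(BQ)/q$.
\end{lemma}

\begin{proof}
Since $ku^*(BQ)/q$ embeds in $(ku/q)^*(BQ)$, it is enough to consider
$L=X^*(BQ)$ for $X=ku$ and $X=ku/q$. The quotient $L/\beta L$ embeds in
$H^*(BQ,\pi_0X)$. By Venkov's theorem \cite{Ve}, the latter is a
finitely generated module for the polynomial ring over $\Z_p$ on the
Chern classes of a faithful representation of $Q$. These classes lift to
$ku^*(BQ)$, so the images in $L/\beta L$ of the kernels of the $\beta^i$
form an ascending chain of submodules. Suppose it is constant for
$i\geq s$.

The $\beta$-power torsion $L_0$ of $L$ then satisfies
$L_0=\ker\beta^s+\beta L_0$, so $\beta^sL_0=\beta^{s+1}L_0=\cdots$. An
element divisible by $\beta^i$ vanishes in $(\tau_{<2i}X)^*(BQ)$. In
each degree these groups are finitely generated $\Z_p$-modules, so there
is no $\lim^1$ term and $L$ is their inverse limit. Hence
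$\beta^sL_0=0$.
\end{proof}

\begin{prop}\label{vanishing}
There is an integer $c\geq1$, depending only on $q$, such that for every
group $Q$ of order dividing $q$ and every $w\in\Z$ the natural map
$$
j[w,w+c)^2(BQ)\to j[w-c,w+1)^2(BQ)
$$
is zero.
\end{prop}

\begin{proof}
There are finitely many such $Q$, and the assertion for $c$ implies the
assertion for $c+1$, so we may fix $Q$. Write $h^n(X)=X^n(BQ)$.

By Atiyah's theorem \cite{At}, $h^1(KU)=0$ and
$h^0(KU)=R(Q)\otimes\Z_p$, where $R(Q)$ is the character ring. Since
$(\psi\chi)(g)=\chi(g^\lambda)=\chi(g)$, the operator $\theta$ acts on
the torsion-free group $h^2(KU)=\beta^{-1}h^0(KU)$ as multiplication by
$\lambda^{-1}-1=-q/\lambda$. Hence $h^2(T)=0$. The group
$h^1(\tau_{<0}T)=H^0(BQ,\pi_{-1}T)$ consists of classes pulled back from
a point, and these lift to $h^1(T)$. So $h^2(j)$ embeds in $h^2(T)$, and
\begin{equation}\label{h2}
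h^2(j)=0 .
\end{equation}

Put $X_m=\tau_{\geq2m}KU$. Bott periodicity identifies $h^n(X_m)$ with
$ku^{n+2m}(BQ)$ and the map $h^n(X_m)\to h^n(X_{m-1})$ with
multiplication by $\beta$, and the colimit of these maps is $h^n(KU)$.
So Lemma~\ref{torsion} says that an element of $h^n(X_m)$ that becomes
zero, or divisible by $q$, in $h^n(KU)$ already does so in
$h^n(X_{m-s})$.

We claim that, for $n=2,3$, an element $x\in h^n(\tau_{\geq w}j)$ that
vanishes in $h^n(j)$ already vanishes in $h^n(\tau_{\geq w-6s}j)$. This
is trivial if $w\leq6s$. Otherwise let $m=\lfloor w/2\rfloor+1$. For
$0\leq i\leq3s$, the fibre of $\theta:X_{m-i}\to X_{m-i}$ is
$\tau_{\geq w-2i}j$, so there are exact sequences
$$
h^{n-1}(X_{m-i})\xrightarrow{\theta}h^{n-1}(X_{m-i})
\xrightarrow{\partial}h^n(\tau_{\geq w-2i}j)\to h^n(X_{m-i}),
$$
compatible with each other and with the sequence for $KU$ and $T$. The
image of $x$ in $h^n(X_m)$ vanishes in $h^n(KU)$, so on passing to $i=s$
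we have $x=\partial y$ for some $y$. Since $x$ vanishes in $h^n(T)$, the
image of $y$ in $h^{n-1}(KU)$ lies in the image of $\theta$, which acts
on this group as $-q/\lambda$. So on passing to $i=2s$ we have $y=qz$
for some $z$. Then $y+\theta(\lambda z)$ vanishes in $h^{n-1}(KU)$, and
so vanishes on passing to $i=3s$. At that stage $x=\partial y=0$, which
proves the claim.

Now let $c=6s+1$ and $x\in h^2(j[w,w+c))$. The boundary of $x$ in
$h^3(\tau_{\geq w+c}j)$ vanishes in $h^3(j)$, and so, by the claim, in
$h^3(\tau_{\geq w+1}j)$. Therefore the image of $x$ in $h^2(j[w,w+1))$
lifts to $h^2(\tau_{\geq w}j)$. By \eqref{h2} and the claim, this lift
vanishes in $h^2(\tau_{\geq w-c}j)$, and so $x$ vanishes in
$h^2(j[w-c,w+1))$.
\end{proof}

We fix this integer $c$.

For a perfect field $F$ of characteristic $p$, let $J_F$ be the tensor
product, over the $p$-complete sphere, of $j$ with the spherical Witt
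vectors of $F$. By \cite[Theorem 5.2.5, Example 5.2.7]{Ell}, it is a
$p$-complete commutative $j$-algebra with the following properties.

\begin{enumerate}
\item[(W1)] $\pi_nJ_F=\pi_nj\otimes_{\Z_p}W(F)$ for all $n$.
\item[(W2)] If $R$ is a connective $p$-complete commutative $j$-algebra,
then the space of commutative $j$-algebra maps $J_F\to R$ is equivalent
to the set of ring homomorphisms $F\to(\pi_0R)/p$.
\end{enumerate}

By (W1) and induction on $b-a$, we have
$J_F[a,b)^*(BQ)=j[a,b)^*(BQ)\otimes_{\Z_p}W(F)$, so
Proposition~\ref{vanishing} also holds with $J_F$ in place of $j$.

We shall call a $J_F$-algebra $\Gamma$ {\bf rigid} if it is finite free,
the $W(F)$-order $\pi_0\Gamma$ is $q$-acyclic, and the map
\begin{equation}\label{rigid}
H^2\bigl(\Gamma;J_F[w,w+c)\bigr)\to H^2\bigl(\Gamma;J_F[w-c,w+1)\bigr)
\end{equation}
is zero for every $w\in\Z$. This notion depends on $q$.

\subsection{Lifting}

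Let $G$ be a finite group, $\hat B=WGb$ a block of $WG$ with defect
group $D$, and $B$ the corresponding block of $kG$. Let $A$ be a
$k$-algebra, and suppose that ${}_AM_B$ and ${}_BM'_A$ give a stable
equivalence of Morita type. Put $E=\End_B(M)$. The algebra $E$ is easy
to lift, because $M$ is projective as a $kG$-module, and we shall lift
$A$ inside it.

\begin{lemma}\label{stable}
The natural map $A\to E$ is injective, and for $n\geq1$ the maps
$$
\HH^n(A,A)\to\Ext^n_{A\text{-}B}(M,M)\leftarrow\HH^n(B,B)
$$
induced by $-\otimes_AM$ and $M\otimes_B-$ are isomorphisms. Also
$\HH^n(A,E/A)=0$ for $n\geq1$.
\end{lemma}

\begin{proof}
As $A$ is a summand of $M\otimes_BM'$, it acts faithfully on $M$. For
the same reason the exact functor $M'\otimes_A-$ is injective on $\Ext$
groups, so for every left $A$-module $X$ the group $\Ext^1_A(X,A)$
embeds in $\Ext^1_B(M'\otimes_AX,M')=0$. Thus $A$ is self-injective, and
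so the groups in the display are groups of stable homomorphisms from
$n$th syzygies. The two functors are exact, preserve projectives, and
induce equivalences between the stable categories of bimodules that are
projective on each side. So the two maps are isomorphisms. By
adjunction, the first is the map $\HH^n(A,A)\to\HH^n(A,E)$, and the last
assertion follows from the long exact sequence.
\end{proof}

Let $\hat M$ be a projective right $WG$-module lifting $M$, and let
$\hat E=\End_{WG}(\hat M)$. By a {\bf lift} of $A$ in $\hat E$, in
$\hat E/p^n$ or in $\hat E\otimes_W\OO$, we mean a subalgebra that is a
direct summand as a module over the base ring and has image $A$ in $E$.

\begin{lemma}\label{witt}
There is a lift $\Lambda$ of $A$ in $\hat E$, and every lift of $A$ in
$\hat E\otimes_W\OO$ is conjugate to $\Lambda\otimes_W\OO$.
\end{lemma}

\begin{proof}
Given a lift $\Lambda_n$ in $\hat E/p^n$, with $n\geq1$, let $Y$ be its
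inverse image in $\hat E/p^{n+1}$. Choose a module decomposition
$\hat E/p^{n+1}=L\oplus L'$ with $L$ reducing to $\Lambda_n$, so that
$Y=L\oplus p^nL'$. Then $Y/pY$ is an extension of $A$ by the square-zero
ideal $E/A$, and it splits because $\HH^2(A,E/A)=0$. The inverse image
in $Y$ of the image of a splitting is a subalgebra, and is the graph of
a linear map $L\to p^nL'$. So it is a lift $\Lambda_{n+1}$ reducing to
$\Lambda_n$. Take $\Lambda=\varprojlim\Lambda_n$.

Let $\varpi$ be a uniformizer of $\OO$. If two lifts in
$\hat E\otimes_W\OO$ agree modulo $\varpi^n$, then modulo $\varpi^{n+1}$
one is obtained from the other by $x\mapsto x+\varpi^nf(x)$, where
$f:A\to E/A$ is a derivation. Since $\HH^1(A,E/A)=0$, conjugation by an
element of the form $1+\varpi^ny$ makes them agree modulo
$\varpi^{n+1}$. The product of these elements converges.
\end{proof}

\begin{prop}\label{lift}
If $|D|\leq q$, then $\Lambda\cong\pi_0\Gamma$ for a rigid $J_k$-algebra
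$\Gamma$.
\end{prop}

\begin{proof}
Write $J=J_k$, and for a set $X$ let $J[X]$ be the free $J$-module on
$X$. Let $\tilde M$ be the finitely generated projective right
$J[G]$-module with $\pi_0\tilde M=\hat M$. Its endomorphism algebra
$\tilde E$ is a finite free $J$-algebra with $\pi_0\tilde E=\hat E$. For
a commutative $J$-algebra $R$, write $E_R=\tilde E\otimes_JR$.

We first construct $\Gamma$, with a map to $\tilde E$, by induction up
the Postnikov tower of $J$. Let $n\geq1$, $R=\tau_{<n}J$ and
$R'=\tau_{\leq n}J$. Suppose we have a finite free $R$-algebra
$\Gamma_R$ and a map $\Gamma_R\to E_R$ that induces the inclusion
$\Lambda\subseteq\hat E$ on $\pi_0$. For $n=1$ this is provided by
Lemma~\ref{witt}. By (S1), $R'$ is the pullback of two maps
$$
\eta,\eta_0:R\to S=R\oplus\Sigma^{n+1}\pi_nJ .
$$
Let $\Gamma_S=\Gamma_R\otimes_{R,\eta}S$. It maps to $E_S$ and, by the
projection $S\to R$, to $\Gamma_R$. We obtain a map
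$$
\Gamma_S\to Y=\Gamma_R\times_{E_R}E_S,
$$
which we regard as a map of $R$-algebras by means of $\eta_0$. Its fibre
is $\Sigma^n\bigl((\hat E/\Lambda)\otimes_W\pi_nJ\bigr)$, so it is a
square-zero extension by (S1). The identity of $\Gamma_R$ and the map
$\eta_0:E_R\to E_S$ define an $R$-algebra map $\Gamma_R\to Y$. By (S2),
the obstruction to lifting it to $\Gamma_S$ lies in
$$
\HH^{n+2}\bigl(\Lambda,(\hat E/\Lambda)\otimes_W\pi_nJ\bigr).
$$
This group is zero by Lemma~\ref{stable}, since the coefficient bimodule
has a finite filtration with quotients $E/A$. So there is a lift
$\rho:\Gamma_R\to\Gamma_S$.

Let $\Gamma_{R'}$ be the pullback of the canonical map
$\Gamma_R\to\Gamma_S$, which lies over $\eta$, and of $\rho$, which lies
over $\eta_0$. It is an $R'$-algebra with $\pi_0\Gamma_{R'}=\Lambda$,
and it maps to $E_R\times_{E_S}E_R=E_{R'}$. A basis of $\Lambda$ gives a
map $(R')^d\to\Gamma_{R'}$. This is the pullback of maps
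$R^d\to\Gamma_R$, $S^d\to\Gamma_S$ and $R^d\to\Gamma_R$, which are
equivalences because they are maps of finite free modules and are
bijective on $\pi_0$. So $\Gamma_{R'}$ is finite free, and the induction
continues. In the limit we get a finite free $J$-algebra $\Gamma$ with
$\pi_0\Gamma=\Lambda$, and a map $\Gamma\to\tilde E$ making $\tilde M$ a
$\Gamma$-$J[G]$-bimodule.

Next we compare the cohomology of $\Gamma$ with that of the block.
Regard $J[G]$-bimodules as $J[G\times G]$-modules. Multiplication by $b$
is given by an idempotent that is central in $\pi_*J[G\times G]$, and so
decomposes the category of bimodules as a product. Let $\tilde B$ be the
resulting summand of the bimodule $J[G]$ with $\pi_0\tilde B=\hat B$.
Then $\tilde M\otimes_{J[G]}\tilde B\simeq\tilde M$, so for each
$J$-module $N$, tensoring with $\tilde M$ gives natural maps
\begin{align*}
\Map_{\Gamma\text{-}\Gamma}(\Gamma,\Gamma\otimes_JN)
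&\to\Map_{\Gamma\text{-}J[G]}(\tilde M,\tilde M\otimes_JN),\\
\Map_{J[G\times G]}(\tilde B,\tilde B\otimes_JN)
&\to\Map_{\Gamma\text{-}J[G]}(\tilde M,\tilde M\otimes_JN).
\end{align*}
Let $C(N)$ be the cofibre of either of them. For $N=k$ they induce the
maps of Lemma~\ref{stable}, so $\pi_{-n}C(k)=0$ for $n\geq1$. The
$W$-module $\pi_{-n}C(W)$ is finitely generated and its reduction modulo
$p$ embeds in $\pi_{-n}C(k)$, so it too is zero for $n\geq1$. By
exactness the same holds with any $N=J[a,a')$ in place of $W$. For these
$N$ we therefore have natural isomorphisms
\begin{equation}\label{compare}
H^n(\Gamma;N)\cong\pi_{-n}\Map_{J[G\times G]}(\tilde B,\tilde B\otimes_JN)
\qquad(n\geq2).
\end{equation}

If $H$ is a finite group, every homomorphism between finitely generated
permutation $WH$-modules lifts to the corresponding $J[H]$-modules.
Indeed, for a subgroup $L$ and a finite $H$-set $X$,
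$$
\pi_0\Map_{J[H]}(J[H/L],J[X])=\bigoplus_xJ^0(BL_x),
$$
where $x$ runs over representatives of the $L$-orbits on $X$, and each
$J^0(BL_x)$ maps onto $H^0(BL_x,W)=W$. Since $D$ is a defect group, the
identity of $\hat B$ factors as
$$
\hat B\to WG\to W[(G\times G)/\Delta D]\to WG\to\hat B .
$$
Lifting the two middle maps gives an endomorphism of $\tilde B$ that is
the identity on $\pi_0$, and hence is an equivalence. So $\tilde B$ is a
retract of $J[(G\times G)/\Delta D]$. The group \eqref{compare} is thus,
naturally in $N$, a retract of
$$
\pi_{-n}\Map_{J[G\times G]}\bigl(J[(G\times G)/\Delta D],J[G]\otimes_JN\bigr)
=\bigoplus_gN^n(BC_D(g)),
$$
where $g$ runs over representatives of the orbits of $D$ acting on $G$
by conjugation. Every $C_D(g)$ has order dividing $q$. Taking $N=W$
shows that $\Lambda$ is $q$-acyclic, and Proposition~\ref{vanishing}
shows that the maps \eqref{rigid} are zero.
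\end{proof}

\subsection{Rigid algebras do not deform}

Let $K$ be any algebraically closed field of characteristic $p$, and let
$V$ be the $t$-adic completion of $K[t^{1/p^\infty}]$. This is a
perfect, complete valuation ring with residue field $K$.

\begin{prop}\label{constant}
Let $\Gamma$ be a rigid $J_K$-algebra and $\Lambda=\pi_0\Gamma$. Let
$\sigma:K\to V$ be a ring homomorphism that induces the identity on
residue fields. Then the two $W(V)$-orders obtained from $\Lambda$ by
extending scalars along $\sigma$ and along the inclusion $K\subseteq V$
are isomorphic.
\end{prop}

\begin{proof}
Write $J=J_K$. We begin by constructing some commutative $J$-algebras.

Let $\Pi$ be the additive monoid of non-negative elements of $\Z[1/p]$.
The monoid algebra $P=\bigoplus_{a\in\Pi}Jt^a$ is a commutative algebra
in $\Pi$-graded $J$-modules. Let $f:\Pi\to\{0,1,\dots,\infty\}$ be a
non-increasing function. Applying $\tau_{<f(a)}$ in each degree $a$ is a
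localization of the category of connective graded $J$-modules. Since $f$
is non-increasing, the maps that it inverts are closed under tensoring
with the generators $Jt^a$, so it is compatible with the tensor product.
By \cite[Proposition 2.2.1.9]{HA},
$$
P_f=\bigoplus_{a\in\Pi}(\tau_{<f(a)}J)\,t^a
$$
is a graded commutative $P$-algebra, with functorial maps $P_f\to P_g$
for $f\geq g$. Let $R_f$ be the $p$-completion of the underlying
ungraded algebra. As $\pi_nJ$ is killed by a power of $p$ for $n>0$,
completion changes only $\pi_0$.

For real $e>0$, let $R_{n,e}$ be $R_f$ for the function with $f(a)=n$ if
$a<e$ and $f(a)=0$ otherwise. Thus $R_{1,e}$ is the ordinary ring
obtained by $p$-adically completing $\bigoplus_{a<e}W(K)t^a$. There are
compatible augmentations $R_{n,e}\to\tau_{<n}J$, sending $t^a$ to zero
for $a>0$.

Let $\hat R$ be the limit of the $R_{\infty,e}$ as $e\to\infty$. The
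transition maps are surjective on homotopy groups, so $\hat R$ is
connective and $\pi_0\hat R=\varprojlim R_{1,e}$. This ring is
$p$-adically complete and $p$-torsion-free, with reduction $V$, so it is
$W(V)$. By (W2), $\sigma$ lifts to a map $\sigma:J\to\hat R$. Put
$$
\Gamma'=\Gamma\otimes_{J,\sigma}\hat R .
$$
This is the only use we make of $\sigma$: the $J$-algebra structure on
$\hat R$ and the $R_f$ is always the original one. For a commutative
$\hat R$-algebra $R$, let us call an equivalence of $R$-algebras
$\Gamma\otimes_JR\to\Gamma'\otimes_{\hat R}R$ a {\bf trivialization}
over $R$. We need one over $W(V)$. By (W2), the composite of $\sigma$
with the augmentation $\hat R\to J$ is homotopic to the identity, so
there is a trivialization $\alpha$ over $J$.

\medskip
\emph{Step 1. For each finite $n\geq1$ there is a trivialization over
$R_{n,e}$ for some $e>0$.}

If $\gamma\in W(K)$, then the image of $\sigma(\gamma)-\gamma$ in
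$R_{1,1}/pq^2$ is a finite linear combination of monomials $t^a$ with
$a>0$, so it vanishes in $R_{1,e}/pq^2$ for small $e$. Applying this to
the structure constants of $\Lambda$, the case $n=1$ follows from
Lemma~\ref{acyclic}(a).

Suppose $\varphi$ is a trivialization over $R_{n,e}$. The trivialization
over $\tau_{<n}J$ that it induces differs from the one induced by
$\alpha$ by an automorphism of $\Gamma\otimes_J\tau_{<n}J$. Extending
this automorphism to $R_{n,e}$ and using it to correct $\varphi$, we may
assume that the two agree. By (S1), $R_{n+1,e}\to R_{n,e}$ is a
square-zero extension, compatibly with the augmentations and with
decreasing $e$. The obstruction to lifting $\varphi$ lies in
$$
H^2\Bigl(\Gamma;\bigoplus_{a<e}(\Sigma^n\pi_nJ)\,t^a\Bigr)
=\bigoplus_{a<e}H^{n+2}(\Gamma;\pi_nJ)\,t^a .
$$
Its constant term is its image under the augmentation, which is zero
because $\alpha$ provides a lift. It has only finitely many other terms,
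so it becomes zero when $e$ is decreased sufficiently. This completes
the induction.

\medskip
\emph{Step 2. A tower of square-zero extensions.}

Choose $e$ such that there is a trivialization over $R_{3c,e}$, and an
integer $\nu$ with $\nu e\geq3c$. For $v\geq1$, let $P^{(v)}$ and
$R^{(v)}$ be $P_f$ and $R_f$ for the function
$$
f(a)=\max\bigl(v-\lfloor\nu a\rfloor,0\bigr).
$$
Then $\pi_0R^{(v)}=R_{1,v/\nu}$. There is a map $R_{3c,e}\to R^{(3c)}$,
and so there is a trivialization $\varphi_{3c}$ over $R^{(3c)}$.

Give the category of $\Pi$-graded $J$-modules the $t$-structure in which
$\pi_i$ of the component of degree $a$ is placed in degree
$i+\lfloor\nu a\rfloor$. This satisfies the hypotheses of (S1), because
$\lfloor\nu a\rfloor+\lfloor\nu a'\rfloor\leq\lfloor\nu(a+a')\rfloor$.
For $u\leq v$ the fibre of $P^{(v)}\to P^{(u)}$ is
\begin{equation}\label{fibre}
\bigoplus_{a\in\Pi}J\bigl[u-\lfloor\nu a\rfloor,\,v-\lfloor\nu a\rfloor\bigr)\,t^a ,
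\end{equation}
which lies in degrees $u,\dots,v-1$ for this $t$-structure. So for fixed
$u$ and $u\leq v\leq2u$, the maps $P^{(v)}\to P^{(u)}$ form a compatible
system of square-zero extensions. Forgetting the grading and
$p$-completing are exact lax symmetric monoidal functors, so the same is
true of the maps $R^{(v)}\to R^{(u)}$. The fibre $N(u,v)$ of
$R^{(v)}\to R^{(u)}$ is the $p$-completion of \eqref{fibre}.

As an ungraded module, \eqref{fibre} has homotopy only in degrees
$0,\dots,v-1$. So $H^2(\Gamma;-)$ commutes with this direct sum, and by
Lemma~\ref{acyclic}(b) the result maps onto $H^2(\Gamma;N(u,v))$.
Applying the vanishing of \eqref{rigid} with $w=v-\lfloor\nu a\rfloor$
for each $a$, we find that
\begin{equation}\label{zero}
H^2\bigl(\Gamma;N(v,v+c)\bigr)\to H^2\bigl(\Gamma;N(v-c,v+1)\bigr)
\end{equation}
is zero for all $v>c$.

\medskip
\emph{Step 3. Successive approximation.}

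Let $v\geq3c$, let $\varphi_v$ be a trivialization over $R^{(v)}$, and
let $\varphi'$ be the trivialization over $R^{(v-c)}$ that it induces.
Since $v+c\leq2(v-c)$, the rings $R^{(v+c)}$, $R^{(v+1)}$ and $R^{(v)}$
are compatible square-zero extensions of $R^{(v-c)}$. Let
$$
o\in H^2\bigl(\Gamma;N(v-c,v+c)\bigr)
$$
be the obstruction, given by Lemma~\ref{obstruction}, to lifting
$\varphi'$ to $R^{(v+c)}$. Its image in $H^2(\Gamma;N(v-c,v))$ is zero,
because $\varphi_v$ lifts $\varphi'$. So $o$ comes from
$H^2(\Gamma;N(v,v+c))$, and by \eqref{zero} its image in
$H^2(\Gamma;N(v-c,v+1))$ is zero. Hence $\varphi'$ lifts to a
trivialization $\varphi_{v+1}$ over $R^{(v+1)}$.

In this way we obtain trivializations $\varphi_v$ for all $v\geq3c$,
such that $\varphi_v$ and $\varphi_{v+1}$ agree over $R^{(v-c)}$. For
each $u$, the isomorphism of orders over $R_{1,u/\nu}$ induced by
$\varphi_v$ is independent of $v$ for large $v$. The limit of these
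isomorphisms is the required isomorphism over $W(V)$.
\end{proof}

\begin{cor}\label{descent}
If $\Gamma$ is a rigid $J_K$-algebra and $m\geq1$, then
$(\pi_0\Gamma)/p^m$ has a basis whose structure constants lie in
$W_m(\overline\F_p)$.
\end{cor}

\begin{proof}
Let $d$ be the rank of $\Gamma$. Using Witt coordinates, bilinear
products on $W_m(-)^d$ form an affine space $X$ over $\F_p$, on which
the algebraic group $H=\GL_d(W_m(-))$ acts by change of basis. Let
$x\in X(K)$ represent $(\pi_0\Gamma)/p^m$, and let $Z$ be the closure of
its orbit. The ideal $I$ of $Z$ is the kernel of the homomorphism
$K[X]\to K[H]$ given by the orbit map.

Let $\sigma$ be as in Proposition~\ref{constant}, and let $L$ be the
field of fractions of $V$. The ideals of $L[X]$ generated by $I$ and by
$\sigma(I)$ are the corresponding kernels for $x$ and $\sigma(x)$. These
two points are in the same $H(V)$-orbit, so the ideals are equal. The
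reduced Gr\"obner basis of an ideal, for a fixed monomial order, is
unique and is preserved by field extension. So $\sigma(u)=u$ for every
coefficient $u$ in the reduced Gr\"obner basis of $I$.

But if $u\in K$ is transcendental over $\F_p$, there is such a $\sigma$
with $\sigma(u)=u+t$. To see this, include $u$ in a transcendence basis
and let $\sigma$ fix the other members. This defines $\sigma$ on the
field that they generate. It extends to the perfect closure because $V$
is perfect, and then to $K$ by Hensel's Lemma.

Hence $Z$ is defined over $\overline\F_p$, and its
$\overline\F_p$-points are dense. The orbit of $x$ is open in $Z$, so it
contains one of them.
\end{proof}

\subsection{Finiteness}

To pass from Corollary~\ref{descent} to a finiteness statement we use
ultraproducts of ring spectra, as in \cite{BSS}.

\begin{prop}\label{finite}
For each $d$, only finitely many $W$-orders of rank $d$, up to
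isomorphism, are of the form $\pi_0\Gamma$ for a rigid $J_k$-algebra
$\Gamma$.
\end{prop}

\begin{proof}
Write $J=J_k$. Suppose that $\Gamma_1,\Gamma_2,\dots$ are rigid of rank
$d$, and that the orders $\Lambda_i=\pi_0\Gamma_i$ are pairwise
non-isomorphic. Choose a non-principal ultrafilter $\mathcal U$ on the
positive integers. The ultraproduct of a sequence of spectra,
$$
X^{\mathcal U}=\varinjlim_{U\in\mathcal U}\prod_{i\in U}X_i ,
$$
is an exact lax symmetric monoidal functor of the sequence, and its
homotopy groups are the ultraproducts of those of the $X_i$. So
$J^{\mathcal U}$ is a commutative $j$-algebra, and the ultraproduct
$\Gamma^{\mathcal U}$ of the $\Gamma_i$ is a $J^{\mathcal U}$-algebra
that is free of rank $d$, with $\pi_0\Gamma^{\mathcal U}$ $q$-acyclic.

For a $J$-module $N$ there is a natural map from the ultraproduct of the
groups $H^n(\Gamma_i;N)$ to $H^n(\Gamma^{\mathcal U};N^{\mathcal U})$.
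If $N$ is concentrated in degree zero, comparing Hochschild complexes
shows that it is an isomorphism, so it is one for all bounded $N$. Hence
the maps \eqref{rigid}, with $\Gamma^{\mathcal U}$ and $J^{\mathcal U}$
in place of $\Gamma$ and $J_F$, are zero.

The field $K=k^{\mathcal U}$ is algebraically closed. The ring
$\pi_0J^{\mathcal U}=W^{\mathcal U}$ is $p$-torsion-free with reduction
$K$, so its $p$-adic completion is $W(K)$. For $n>0$ the group $\pi_nj$
is finite, so $\pi_nJ^{\mathcal U}=\pi_nj\otimes_{\Z_p}W(K)$. Therefore
the map given by (W2) from $J_K$ to the $p$-completion of
$J^{\mathcal U}$ is an equivalence. Let
$$
\Gamma_\infty=\Gamma^{\mathcal U}\otimes_{J^{\mathcal U}}J_K .
$$
Each map $J^{\mathcal U}[a,b)\to J_K[a,b)$ is an equivalence modulo $p$.
By Lemma~\ref{acyclic}(b), the map
$$
H^2\bigl(\Gamma^{\mathcal U};J^{\mathcal U}[a,b)\bigr)\to
H^2\bigl(\Gamma^{\mathcal U};J_K[a,b)\bigr)
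=H^2\bigl(\Gamma_\infty;J_K[a,b)\bigr)
$$
is surjective. It follows that $\Gamma_\infty$ is a rigid $J_K$-algebra.

Let $p^m=pq^2$. The $W_m(K)$-algebra $(\pi_0\Gamma_\infty)/p^m$ is the
ultraproduct of the $\Lambda_i/p^m$, and by Corollary~\ref{descent} it
has a basis with structure constants in
$W_m(\overline\F_p)\subseteq W_m(k)$. By \L o\'s's theorem,
$\Lambda_i/p^m$ has a basis with these same structure constants for all
$i$ in some member of $\mathcal U$. By Lemma~\ref{acyclic}(a),
infinitely many of the $\Lambda_i$ are isomorphic, which is a
contradiction.
\end{proof}

We can now put the pieces together.

\begin{thm}\label{main}
For each $d\geq1$ there are finitely many $W$-orders
$\Lambda_1,\dots,\Lambda_r$ with the following properties.

\textup{(a)} Every $k$-algebra of dimension $d$ that is stably
equivalent of Morita type, or derived equivalent, to a block of $kG$ for
some finite group $G$ is isomorphic to some $\Lambda_i\otimes_Wk$.

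\textup{(b)} Every $\OO$-order of rank $d$ that is stably equivalent of
Morita type to a block of $\OO G$ for some finite group $G$ is
isomorphic to some $\Lambda_i\otimes_W\OO$.
\end{thm}

\begin{proof}
Choose a power $q$ of $p$ with $q>d^d$, and let
$\Lambda_1,\dots,\Lambda_r$ be the orders of Proposition~\ref{finite}.

(a) An algebra derived equivalent to a block is symmetric, and is stably
equivalent of Morita type to the block \cite[Corollaries 5.3 and
5.5]{Ri91}. So let $A$ have dimension $d$ and be stably equivalent of
Morita type to a block $B$ with defect group $D$. The cokernel of the
Cartan matrix is the Grothendieck group of modules modulo the classes of
projectives, so it is the same for $A$ as for $B$. For $B$ it is a
finite group of exponent $|D|$, since $|D|$ is the largest elementary
divisor of the Cartan matrix. The Cartan matrix $C_A$ of $A$ has at most
$d$ rows, and its entries are non-negative with sum at most $d$. Hence
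$|D|\leq|\det C_A|\leq d^d<q$. By Proposition~\ref{lift}, the lift
$\Lambda$ of $A$ given by Lemma~\ref{witt} is isomorphic to one of the
$\Lambda_i$.

(b) Let $A_\OO$ be such an order, and $M_\OO$ a bimodule giving the
equivalence. Their reductions $A$ and $M$ are as in (a). As a projective
right $\OO G$-module lifting $M$, the module $M_\OO$ is isomorphic to
$\hat M\otimes_W\OO$. The resulting map $A_\OO\to\hat E\otimes_W\OO$
reduces to the inclusion $A\subseteq E$, so it is an isomorphism onto a
lift of $A$. By Lemma~\ref{witt}, $A_\OO\cong\Lambda\otimes_W\OO$.
\end{proof}

\section{Applications}

We start with the question from \cite{Ri13}. Theorem~\ref{main} answers
it for all blocks with a given defect group at once.

\begin{cor}\label{rickard}
Let $D$ be a finite $p$-group and $n$ a positive integer. There are only
finitely many Morita equivalence classes of $k$-algebras that have all
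Cartan invariants at most $n$ and are derived equivalent to a block with
defect group $D$.
\end{cor}

\begin{proof}
A block with defect group $D$ has at most $|D|^2$ simple modules
\cite{BF}, and the number of simple modules is a derived invariant. The
dimension of a basic algebra is the sum of its Cartan invariants, so the
basic algebras in question have dimension at most $n|D|^4$.
\end{proof}

So the derived equivalence class of a block contains infinitely many
Morita equivalence classes if and only if its Cartan invariants are
unbounded. The test for infiniteness used in \cite{Ri13} is therefore
necessary as well as sufficient.

A Morita equivalence is a stable equivalence of Morita type, so we can
apply the same argument, with Theorem~\ref{main}(b), to the basic orders
of blocks over $\OO$.

\begin{cor}\label{donovan}
Any family of blocks over $k$ or over $\OO$, with defect groups of
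bounded order and with bounded Cartan invariants, falls into finitely
many Morita equivalence classes. In particular, for each finite
$p$-group $D$, the weak form of Donovan's Conjecture, Donovan's
Conjecture over $k$ and Donovan's Conjecture over $\OO$ are equivalent.
\end{cor}

Thus the hypothesis on Morita--Frobenius numbers can be dropped from the
criteria of \cite{Ke} and \cite{EEL}. Also, D\"uvel's reduction
\cite{Du} of the weak conjecture to quasisimple groups becomes a
reduction of Donovan's Conjecture itself.

Whenever the Cartan invariants of a class of blocks can be bounded
without the Classification, we now get Donovan's Conjecture for that
class without it. Here are two cases.

First, a block with defect group $D$ and one simple module has Cartan
matrix $(|D|)$. So for every $D$ there are only finitely many Morita
equivalence classes of such blocks, over $k$ and over $\OO$.

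Second, let $p=2$ and let $D$ be dihedral, semidihedral or generalized
quaternion. Erdmann's work \cite{Er} leaves finitely many possible
Cartan matrices for each $D$, so Donovan's Conjecture holds for these
groups over $k$ and over $\OO$. The quaternion case was proved in
\cite{EEKLS} using the Classification, together with much more precise
information, and the semidihedral case over $\OO$ was left open there.

Finally, the scalars can be bounded for algebras that are not themselves
blocks.

\begin{cor}\label{field}
For each $d$ there is a finite subfield of $k$ over which all the
algebras in Theorem~\ref{main}\textup{(a)} are defined.
\end{cor}

\begin{proof}
Apply Corollary~\ref{descent}, with $K=k$ and $m=1$, to each of
$\Lambda_1,\dots,\Lambda_r$, and take the field generated by the
resulting structure constants.
\end{proof}

\section{Questions and concluding remarks}

The use of an ultraproduct means that we have no explicit bound for the
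number of algebras in Theorem~\ref{main}, or for the field in
Corollary~\ref{field}. Within one derived equivalence class it is
possible that the field need not grow with the dimension at all. Chuang
and Kessar \cite{CK} prove a result in this direction for perverse
equivalences.

\begin{question}
Given a block, is there one finite field over which all the algebras
derived equivalent to it are defined?
\end{question}

Rickard also asked \cite[Question 2]{Ri13} whether any of the algebras
he constructed can be shown, without the Classification, not to be
Morita equivalent to a block. We have not answered this. By
Proposition~\ref{lift}, his algebras have rigid lifts just as blocks do,
so rigidity cannot distinguish them from blocks, and cannot by itself
bound Cartan invariants.

On the other hand, the existence of a rigid lift is a necessary
condition for an algebra to be Morita equivalent to a block, and it
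excludes all but finitely many algebras of each dimension. It would be
interesting to make it explicit in a small case.

\begin{question}
For which values of the scalars in Erdmann's algebras of semidihedral
and quaternion type is there a rigid lift?
\end{question}

\end{document}
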